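# Deterministic approximate counting for Ising models up to the spectral threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose the eigenvalues of the interaction matrix of an Ising model lie in an interval of length $\alpha$. For $\alpha<1$, Markov chains give a randomized approximation scheme for the partition function. For $\alpha>1$, approximation is NP-hard. We give a deterministic algorithm for every $\alpha<1$, with arbitrary external fields and no other assumption on the matrix. It achieves relative error $\varepsilon$ in time $\exp(O(\log^3(n/\varepsilon)))$. It also shows that, unless P = NP, the free energy per spin has a deterministic polynomial-time approximation scheme exactly when $\alpha\le1$. The method extends to Ising models of bounded norm whose covariance stays bounded under all fields and at all higher temperatures. It also approximates the volume of a symmetric polytope with $2m$ facets within $e^{\varepsilon m}$ in deterministic polynomial time.

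## 1. Introduction

For a symmetric matrix $J\in\mathbb R^{n\times n}$ and $h\in\mathbb R^n$, let
$$Z(J,h)=\sum_{x\in\{\pm1\}^n}\exp\big(\tfrac12x^\top Jx+\langle h,x\rangle\big).$$
Let $\mu_{J,h}$ be the Gibbs measure and $m(J,h)$ its mean. Write $\operatorname{width}(J)=\lambda_{\max}(J)-\lambda_{\min}(J)$. Throughout, $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the spectral norm.

### 1.1 Previous results

For randomized algorithms the threshold is known. If $\operatorname{width}(J)\le1-\delta$, Glauber dynamics mixes rapidly for every field, which gives an FPRAS [EKZ, AJKPV], building on [BB]. For every $\alpha>1$ there is $c>0$ such that approximating $Z(J,0)$ within $2^{cn}$ is NP-hard on matrices of width less than $\alpha$ [GKK].

We ask whether the same threshold can be reached without randomness. Known deterministic results need additional structure.

* **Bounded row sums.** Barvinok and Barvinok [BaBa] give a quasi-polynomial algorithm under a bound on $\sum_j|J_{ij}|$. Yin and Zhang [YZ] give an FPTAS without degree restrictions, under a condition of this type and in the zero-field tree-uniqueness regime.
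* **Small entries.** Yi [Yi] gives an FPTAS when $h=0$, $|J_{ij}|=O(1/n)$ and $\lambda_{\max}(J)\le1-\delta$.
* **Small Frobenius norm.** Mean-field methods approximate $\log Z$ within $o(n)$ when $\operatorname{Tr}J^2=o(n)$ [JKR]. Bhattacharya and Sen [BS] compute $m(J,h)$ within $o(\sqrt n)$ when $\|J\|$ is also small, and treat Gaussian $J$ by message passing.
* **Random matrices.** Bencs, Huang, Lee, Liu and Regts [BHLLR] give a quasi-polynomial algorithm for the zero-field Sherrington–Kirkpatrick (SK) model at $\beta<1$. Polynomial-time algorithms have followed (see [YZ, §1.2]), and Wu [Wu] treats weak fields.
* **Sparse graphs.** Montanari and Ren [MR] show that, under the width condition, the free energy per spin converges along left-convergent graph sequences.

None of these covers, for example, $J=H/(100\sqrt n)$ with $H$ a symmetric Hadamard matrix. To my knowledge, no deterministic subexponential-time approximation scheme was known under any fixed positive bound on the width alone.

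Zero-free interpolation in the temperature fails in this generality. Take a star with $n$ leaves, couplings $\beta/\sqrt n$, field $1$ on the leaves and field $0$ at the centre. Its width is $2\beta$, but
$$Z(zJ,h)=\big(2\cosh(1+z\beta/\sqrt n)\big)^n+\big(2\cosh(1-z\beta/\sqrt n)\big)^n$$
vanishes at an imaginary $z$ of order $n^{-1/2}$.

### 1.2 New results

Inputs are rational, $\varepsilon,\delta\in(0,1/2)$, and running times omit a factor polynomial in the input length. Call $(\hat z,\hat m)$ an **$\varepsilon$-solution** if
$$|\hat z-\log Z(J,h)|\le\varepsilon n\qquad\text{and}\qquad|\hat m-m(J,h)|\le\varepsilon\sqrt n .$$
An $(\varepsilon/n)$-solution gives $Z$ within a factor $e^{\pm\varepsilon}$, and every marginal within $\varepsilon$.

**Theorem 1.** If $\operatorname{width}(J)\le1-\delta$, then for every $h$ an $\varepsilon$-solution can be computed deterministically in time
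$$(n/\varepsilon)^{\delta^{-O(1)}\log^2(1/\varepsilon)}.$$
In particular, $Z(J,h)$ can be approximated within $e^{\pm\varepsilon}$ in time $\exp\big(\delta^{-O(1)}\log^3(n/\varepsilon)\big)$.

**Corollary 2.** Consider matrices of width at most $\alpha$. If $\alpha\le1$, then for each fixed $\varepsilon$ one can compute $\frac1n\log Z(J,h)$ within $\varepsilon$ in deterministic polynomial time. If $\alpha>1$, this is impossible for small $\varepsilon$ unless P = NP.

The next theorem derandomizes the bounded-covariance criterion for rapid mixing that comes from stochastic localization [CE].

**Theorem 3.** Let $C,\Lambda\ge1$ be given. Suppose $\|J\|\le\Lambda$, and $\|\operatorname{Cov}(\mu_{tJ,h'})\|\le C$ for all $t\in[0,1]$ and $h'\in\mathbb R^n$. Then for every $h$ an $\varepsilon$-solution can be computed deterministically in time $(n/\varepsilon)^{2^{O(C\Lambda)}\log^2(1/\varepsilon)}$.

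**Corollary 4.** Fix $\beta<1/2$. With probability $1-o(1)$ over the SK interaction matrix, a deterministic algorithm computes an $\varepsilon$-solution in time $(n/\varepsilon)^{O_\beta(\log^2(1/\varepsilon))}$ for every field $h$. The field may depend on the matrix.

The same argument applies to volumes.

**Theorem 5.** Fix $\varepsilon$. Given a bounded polytope $P=\{x\in\mathbb R^d:|\langle a_i,x\rangle|\le1,\ 1\le i\le m\}$, one can compute $\operatorname{vol}(P)$ within a factor $e^{\varepsilon m}$ in deterministic polynomial time.

For $m=O(d)$, this gives a factor $(1+\varepsilon)^d$. The polynomial-time estimate of Barvinok and Rudelson [BR] gives a factor $4.89^{2m-d}$ here. Dadush [Da] achieves $(1+\varepsilon)^d$ for general convex bodies, in time $(1/\varepsilon)^{O(d)}$.

Our running time for relative error is quasi-polynomial. We do not obtain an FPTAS.

### 1.3 The method

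We start from the key idea of Bhattacharya and Sen [BS]. The mean-field map $u\mapsto\tanh(Ju+h)$ is an $\ell^2$ contraction when $\|J\|$ is small. Hence any vector that approximately solves the mean-field equation is close to the output of the iteration. They apply this to the Gibbs mean, which is an approximate solution when $\operatorname{Tr}J^2=o(n)$.

For general $J$ the iteration is biased. Damping it and adding Gaussian noise removes the bias, because the result is a Langevin algorithm. We then replace the noise by a distribution of small support that matches $O(\log(1/\varepsilon))$ Gaussian moments.

To justify the replacement, we apply the contraction argument to a new approximate solution: *the low-degree Hermite truncation of the Gaussian trajectory*. We show that this polynomial nearly satisfies the recursion even under the substitute noise. By contraction it is close to the trajectory that the algorithm computes. Being of low degree, it has the same mean under both noises.

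The other ingredients are known. The Gaussian decomposition is the Hubbard–Stratonovich transform, used as in [BB, CE]. Averaging independent moment-matching vectors and replacing them one at a time is due to Kane [Ka]. Lemma 12 is a standard synchronous coupling estimate, and Lemma 15 is Carathéodory's construction of cubature rules.

## 2. Ladders

Fix a sign $s\in\{\pm1\}$. For $K\succeq0$ and $\zeta\sim N(0,K)$, define
$$\Psi_K(h)=\log\mathbb E\prod_{i=1}^n\cosh(h_i+\zeta_i)^s,\qquad F_K=\nabla\Psi_K,\qquad\chi(K)=\sup_h\|\nabla^2\Psi_K(h)\|.$$
Thus $F_0=s\tanh$, applied entrywise, and $\chi(0)=1$.

For $s=1$, expanding the product gives $\Psi_K(h)=\log Z(K,h)-n\log2$. Then $F_K$ is the Gibbs mean and $\nabla^2\Psi_K$ is the Gibbs covariance. The sign $s=-1$ is used only for Theorem 5.

For $\Delta\succeq0$ and a standard Gaussian vector $g$, we have $e^{\Psi_{K+\Delta}(h)}=\mathbb E\,e^{\Psi_K(h+\Delta^{1/2}g)}$. Let
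$$\pi(dw)\propto\exp\big(-\tfrac12|w|^2+\Psi_K(h+\Delta^{1/2}w)\big)\,dw,\qquad\psi=h+\Delta^{1/2}w .$$
Differentiating in $h$ gives
$$F_{K+\Delta}(h)=\mathbb E_\pi F_K(\psi),\qquad\nabla^2\Psi_{K+\Delta}(h)=\mathbb E_\pi\nabla^2\Psi_K(\psi)+\operatorname{Cov}_\pi\big(F_K(\psi)\big).\tag{1}$$
The case $K=0$ of (1) shows that $|F_K|\le\sqrt n$ and $\chi(K)\le2n$ for every $K$.

**Lemma 6.** If $\chi=\chi(K)$ satisfies $\chi\|\Delta\|<1$, then $\chi(K+\Delta)\le\chi/(1-\chi\|\Delta\|)$.

*Proof.* The measure $\pi$ is $(1-\chi\|\Delta\|)$-strongly log-concave, and $w\mapsto F_K(\psi)$ is $\chi\|\Delta\|^{1/2}$-Lipschitz. By the Poincaré inequality for strongly log-concave measures, the covariance in (1) has norm at most $\chi^2\|\Delta\|/(1-\chi\|\Delta\|)$. The other term has norm at most $\chi$. ∎

A **ladder** of length $r\ge1$ for $K$ is a sequence $0=K_0\preceq K_1\preceq\dots\preceq K_r=K$ for which there exist $1\le C_0\le\dots\le C_r$ with
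$$\chi(K_j)\le C_j\quad(j\le r),\qquad\|K_{j+1}-K_j\|\le\frac1{4C_j}\quad(j<r).$$
Replacing $C_j$ by $\min(C_j,2n)$, we may assume $C_j\le2n$. Write $F_j=F_{K_j}$.

**Theorem 7.** Given $s$, $h$, $\varepsilon$ and a ladder of length $r$ for $K$, one can deterministically compute $F_K(h)$ within $\varepsilon\sqrt n$, and $\Psi_K(h)$ within $\varepsilon n$, in time $(n/\varepsilon)^{2^{O(r)}\log^2(1/\varepsilon)}$.

Sections 3–5 prove Theorem 7. Section 6 deduces the results of Section 1.2.

## 3. Tame maps

### 3.1 A dimension-free norm

For a smooth map $X:\mathbb R^p\to\mathbb R^n$, view $D^lX(y)$ as an $n\times p^l$ matrix. Put
$$|X|_l=\frac1{l!}\sup_y\|D^lX(y)\|,\qquad[X]_R=\sum_{l\ge1}R^l|X|_l .$$
The seminorm $[\cdot]_R$ ignores additive constants and satisfies $[AX]_R\le\|A\|[X]_R$ for matrices $A$.

**Lemma 8.** If $[X]_R\le a$, then $[F\circ X]_R\le[F]_a$.

*Proof.* By Faà di Bruno's formula, $D^l(F\circ X)$ is a sum over set partitions $\{S_1,\dots,S_q\}$ of $\{1,\dots,l\}$. Up to a permutation of columns, the corresponding term is
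$$D^qF(X)\,\big(D^{|S_1|}X\otimes\dots\otimes D^{|S_q|}X\big).$$
The spectral norm is multiplicative under Kronecker products. So $\sum_l|F\circ X|_lz^l$ is dominated coefficientwise by $\sum_q|F|_q\big(\sum_l|X|_lz^l\big)^q$. Set $z=R$. ∎

### 3.2 Commuting with Hermite truncation

Fix integers $N\ge1$ and $k\ge4$, and put $\rho=32\sqrt k$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^N$. Let $\nu$ be a finitely supported probability measure that agrees with $\gamma$ on all polynomials of degree at most $4k$. Write $\|\cdot\|_\gamma$ and $\|\cdot\|_\nu$ for the $L^2$ norms of scalar or vector functions.

Let $\Pi$ be the orthogonal projection in $L^2(\gamma)$ onto polynomials of degree less than $k$, applied coordinatewise. Then
$$\|\Pi X\|_\nu=\|\Pi X\|_\gamma\le\|X\|_\gamma,\qquad\mathbb E_\nu\Pi X=\mathbb E_\gamma X.\tag{2}$$

A smooth map $F:\mathbb R^n\to\mathbb R^n$ is **$(C,a,\tau)$-tame** if:

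* **(T1)** $F$ is $C$-Lipschitz;
* **(T2)** $[F]_a\le2Ca$;
* **(T3)** $\|F(\Pi X)-\Pi(F\circ X)\|_\nu\le\tau$ for every smooth $X:\mathbb R^N\to\mathbb R^n$ with $[X]_\rho\le a$.

**Lemma 9.** $F_0$ is $(1,\frac14,2^{-k}\sqrt n)$-tame.

*Proof.* The sign $s$ plays no role, and (T1) is clear. Put $a=1/4$.

On the strip $|\operatorname{Im}z|\le\pi/4$, the function $\tanh$ is analytic and bounded by $1$. The rows of $D^lF_0$ have disjoint supports, each with at most one entry. Cauchy's estimate therefore gives $|F_0|_l\le(4/\pi)^l$. Hence $[F_0]_a\le\frac14+\sum_{l\ge2}\pi^{-l}\le\frac12$, which is (T2).

For (T3), each coordinate of $X$ also has $[\cdot]_\rho\le a$. So it suffices to prove the bound $2^{-k}$ for scalar $X$.

*Step 1: Hermite components.* Write $X=\sum_{l\ge0}X_l$, with $X_l$ of Hermite degree $l$. We use the standard identity
$$\mathbb E_\gamma|D^lX|^2=\sum_{i\ge l}\frac{i!}{(i-l)!}\|X_i\|_\gamma^2 .$$
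Since $|D^lX|\le a\,l!\,\rho^{-l}$, it gives
$$\Big(\sum_{i\ge l}\|X_i\|_\gamma^2\Big)^{1/2}\le a\sqrt{l!}\,\rho^{-l}\le a\,(\sqrt l/\rho)^l\qquad(l\ge1).\tag{3}$$
In particular, $P=\Pi X$ satisfies $\|X-P\|_\gamma\le32^{-k}$.

*Step 2: a pointwise approximation.* For $y\in\mathbb R^N$, put
$$u(y)=\max_{1\le l<k}|X_l(y)/a|^{1/l},\qquad f_y(z)=\tanh\Big(X_0+\sum_{l=1}^{k-1}z^lX_l(y)\Big).$$
Since $X_0$ is a constant, the Taylor coefficient $c_i(y)$ of $z^i$ in $f_y$ is a polynomial in $y$ of degree at most $i$. So $Q=\sum_{i<k}c_i$ has degree less than $k$.

For $|z|\le1/(2u)$, we have $|\sum_{l=1}^{k-1}z^lX_l|\le a<\pi/4$. Thus $f_y$ is analytic and bounded by $1$ on this disc, and $|c_i|\le(2u)^i$. There are two cases.

* If $u\le1/4$, then $|f_y(1)-Q|\le\sum_{i\ge k}(2u)^i\le2(2u)^k$.
* If $u>1/4$, then $|f_y(1)|\le1\le(4u)^k$ and $|Q|\le\sum_{i<k}2^{-i}(4u)^i\le2(4u)^k$.

Therefore, at every $y$,
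$$|\tanh P-Q|\le3(4u)^k.\tag{4}$$

*Step 3: moments of $u$.* For $1\le l<k$, let $q=2\lceil k/l\rceil$, so that $2k\le ql\le4k$. The polynomial $X_l^q$ has the same mean under $\nu$ and $\gamma$. Gaussian hypercontractivity and (3) show that, under either measure,
$$\|X_l/a\|_{L^q}\le q^{l/2}(\sqrt l/\rho)^l\le(2\sqrt k/\rho)^l=16^{-l}.$$
Since $2k/l\le q$, it follows that $\mathbb E|X_l/a|^{2k/l}\le16^{-2k}$. Summing over $l$ gives $\mathbb E u^{2k}\le k\,16^{-2k}$. By (4), both $\|\tanh P-Q\|_\nu$ and $\|\tanh P-Q\|_\gamma$ are at most $3\sqrt k\,4^{-k}$.

*Step 4: conclusion.* Using $\Pi Q=Q$ and (2),
$$\begin{aligned}\|\tanh P-\Pi\tanh X\|_\nu&\le\|\tanh P-Q\|_\nu+\|Q-\tanh X\|_\gamma\\&\le6\sqrt k\,4^{-k}+\|P-X\|_\gamma\\&\le6\sqrt k\,4^{-k}+32^{-k}.\end{aligned}$$
This is at most $2^{-k}$ for $k\ge4$. ∎

## 4. The noisy mean-field iteration

Fix $j<r$, and abbreviate $F=F_j$, $C=C_j$ and $\Delta=K_{j+1}-K_j$. Then $C\|\Delta\|\le1/4$ and $\|\Delta\|\le1/4$.

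For a step size $\eta\in(0,1)$, a horizon $T$ and noise $\xi=(\xi_0,\dots,\xi_{T-1})\in\mathbb R^{nT}$, consider
$$\phi_0=h,\qquad\phi_{t+1}=(1-\eta)\phi_t+\eta\big(h+\Delta F(\phi_t)\big)+\sqrt{2\eta}\,\Delta^{1/2}\xi_t.\tag{5}$$
When $F=\tanh$, this is the iteration of [BS], written for the local fields, with damping and noise.

We use an unrolled form. Put $\omega_{ti}=\eta(1-\eta)^{t-1-i}$, so that $\sum_{i<t}\omega_{ti}\le1$. For inputs $u=(u_0,\dots,u_T)$, define
$$\phi_t(u)=u_t+\sum_{i<t}\omega_{ti}\,\Delta F(\phi_i(u)),\qquad\mathcal N(u)=F(\phi_T(u)).\tag{6}$$
Iteration (5) is the case $u_t=h+B_t\xi$, which we write as $u=h+B\xi$, where
$$B_t\xi=\sqrt{2\eta}\sum_{i<t}(1-\eta)^{t-1-i}\Delta^{1/2}\xi_i .$$
Since $B_tB_t^\top\preceq2\Delta$, we have $\|B_t\|\le1$.

The next lemma is the contraction argument of [BS], in the form we need.

**Lemma 10.** Let $u_t,v_t$ be random vectors, and put $y_t=u_t+\sum_{i<t}\omega_{ti}\Delta v_i$. If $\|v_t-F(y_t)\|_{L^2}\le\tau$ for all $t\le T$, then $\|v_T-\mathcal N(u)\|_{L^2}\le2\tau$.

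*Proof.* Let $e_t=\|v_t-F(\phi_t(u))\|_{L^2}$. Then
$$e_t\le\tau+C\|y_t-\phi_t(u)\|_{L^2}\le\tau+\tfrac14\max_{i<t}e_i .$$
By induction, $e_t\le4\tau/3$. ∎

**Lemma 11.** Suppose $F$ is $(C,a,\tau)$-tame. Let $U_0,\dots,U_T:\mathbb R^p\to\mathbb R^n$ be smooth, with $[U_t]_R\le a/2$.

1. We have $[\mathcal N(U)]_R\le2Ca$.
2. If $p=N$ and $R=\rho$, then $\|\mathcal N(\Pi U)-\Pi\,\mathcal N(U)\|_\nu\le2\tau$.

*Proof.* Let $\Phi_t=\phi_t(U)$. We claim that $[\Phi_t]_R\le a$. If this holds for all $i<t$, then Lemma 8 and (T2) give $[F\circ\Phi_i]_R\le2Ca$. By (6),
$$[\Phi_t]_R\le a/2+2Ca\|\Delta\|\le a.$$
This proves the claim. Lemma 8 and (T2) now give part 1.

For part 2, apply Lemma 10 under $\nu$, with $u_t=\Pi U_t$ and $v_t=\Pi(F\circ\Phi_t)$. Applying the linear map $\Pi$ to (6) shows that $y_t=\Pi\Phi_t$. So the hypothesis of Lemma 10 is exactly (T3) for $X=\Phi_t$. ∎

**Lemma 12.** For a standard Gaussian vector $g\in\mathbb R^{nT}$ and every $h$,
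$$|\mathbb E\,\mathcal N(h+Bg)-F_{j+1}(h)|\le C\sqrt n\,\big(e^{-3\eta T/4}+4\sqrt\eta\big).$$

*Proof.* Run the stationary Langevin diffusion for the measure $\pi$ of Section 2, with $K=K_j$. Its drift is Lipschitz. The process $\psi=h+\Delta^{1/2}w$ satisfies
$$d\psi=b(\psi)\,dt+\sqrt2\,\Delta^{1/2}dW,\qquad b(x)=h-x+\Delta F(x).$$
By (1), $\mathbb EF(\psi(t))=F_{j+1}(h)$.

Variation of constants gives
$$\|\psi(t)-h\|_{L^2}\le e^{-t}\|\psi(0)-h\|_{L^2}+\|\Delta\|\sqrt n+\sqrt{\operatorname{Tr}\Delta}.$$
Letting $t\to\infty$ and using stationarity, we get $\|\psi(t)-h\|_{L^2}\le\frac34\sqrt n$. Hence $\|b(\psi(t))\|_{L^2}\le\sqrt n$. For $0\le\theta\le\eta$, it follows that
$$\|\psi(t+\theta)-\psi(t)\|_{L^2}\le\theta\sqrt n+\sqrt{\theta n/2}\le2\sqrt{\eta n}.$$

Drive (5) with the normalized increments of $W$, and let $e_t=\|\phi_t-\psi(t\eta)\|_{L^2}$. The map $b$ is $\frac54$-Lipschitz, and $x\mapsto x+\eta b(x)$ is $(1-\frac34\eta)$-Lipschitz. Thus
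$$e_{t+1}\le(1-\tfrac34\eta)e_t+3\eta^{3/2}\sqrt n,\qquad e_0\le\sqrt n .$$
So $e_T\le\sqrt n\,(e^{-3\eta T/4}+4\sqrt\eta)$. Finally, $F$ is $C$-Lipschitz. ∎

We can now propagate tameness up the ladder.

**Proposition 13.** For $0\le j\le r$, the map $F_j$ is $(C_j,a_j,\tau_j)$-tame, where $a_j=8^{-j}/4$ and $\tau_j=2^{j-k}\sqrt n$.

*Proof.* Property (T1) holds by the definition of a ladder. The case $j=0$ is Lemma 9. Assume the claim for $j$, and put
$$G(h)=\mathbb E\,\mathcal N(h+Bg).$$
In this proof $\eta$ and $T$ are auxiliary parameters, unrelated to $N$ and $\nu$. By Lemma 12, $G\to F_{j+1}$ uniformly as $\eta\to0$ and $\eta T\to\infty$.

*(T2).* For fixed $g$, apply Lemma 11(1) to the maps $U_t(h)=h+B_tg$, with $R=a_j/2$. Averaging over $g$ gives $[G]_{a_j/2}\le2C_ja_j$.

Derivatives of each order are therefore bounded uniformly in $\eta$ and $T$. By Arzelà–Ascoli, they converge locally uniformly to those of $F_{j+1}$. Fatou's lemma gives $[F_{j+1}]_{a_j/2}\le2C_ja_j$.

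Now shrink the radius by a factor $4$. Every term of order at least two shrinks by a factor at least $16$, and (T1) bounds the first-order term. Thus
$$[F_{j+1}]_{a_j/8}\le C_{j+1}\frac{a_j}8+\frac{2C_ja_j}{16}\le2C_{j+1}a_{j+1}.$$

*(T3).* Let $[X]_\rho\le a_{j+1}$. For fixed $g$, apply Lemma 11(2) to $U_t=X+B_tg$, for which $\Pi U_t=\Pi X+B_tg$. Averaging over $g$ and using Minkowski's inequality gives
$$\|G(\Pi X)-\Pi(G\circ X)\|_\nu\le2\tau_j .$$
By uniform convergence and (2), the same bound holds with $F_{j+1}$ in place of $G$. ∎

**Proposition 14.** Suppose $N=nT$, and put $L=2^{16+6r}k$. Let $\xi=L^{-1/2}(Y_1+\dots+Y_L)$, where the $Y_i$ are independent with law $\nu$. Then, at every level $j<r$ and for every $h$,
$$|\mathbb E\,\mathcal N(h+B\xi)-\mathbb E\,\mathcal N(h+Bg)|\le2L\tau_j .$$

*Proof.* Replace the $Y_i$ by independent standard Gaussians, one at a time. In one replacement, condition on the other summands. As functions of the remaining summand $y$, the inputs are
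$$U_t(y)=h+B_t(z+y/\sqrt L)$$
for a fixed vector $z$. They are affine, so $\Pi U=U$. Also $[U_t]_\rho\le\rho/\sqrt L=a_r/2\le a_j/2$.

Lemma 11(2) gives $\|\mathcal N(U)-\Pi\,\mathcal N(U)\|_\nu\le2\tau_j$. By (2), it follows that $|\mathbb E_\nu\mathcal N(U)-\mathbb E_\gamma\mathcal N(U)|\le2\tau_j$. Sum over the $L$ replacements. ∎

## 5. Proof of Theorem 7

### 5.1 Constructing the noise

**Lemma 15.** A measure $\nu$ as in Section 3.2 can be constructed deterministically in time $(N+k)^{O(k)}$. It has rational atoms and weights, and at most $(N+1)^{4k}$ atoms.

*Proof.* In one dimension, take the Gauss–Hermite rule with $4k+1$ nodes. Its nodes are $O(\sqrt k)$ in absolute value. Its weights, and the gaps between its nodes, are at least $2^{-\operatorname{poly}(k)}$.

Round the nodes to $\operatorname{poly}(k)$ bits, and solve the Vandermonde system for the Gaussian moments of orders $0,\dots,4k$. The inverse of this system has norm at most $2^{\operatorname{poly}(k)}$. So, with enough bits, the resulting rational weights remain positive.

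Now add coordinates one at a time. At each step, take the product of the current measure with the one-dimensional rule. Its weights are a nonnegative solution of the moment equations, of which there are at most $(N+1)^{4k}$. Use linear programming to replace this solution by a basic feasible one, which has at most that many nonzero weights. The coefficients of the equations have $\operatorname{poly}(k)$ bits at every step, so bit lengths do not accumulate. ∎

### 5.2 Computing $F_K(h)$

Set
$$\kappa=2^{-r-3}\varepsilon,\qquad\eta=\Big(\frac\kappa{16n}\Big)^2,\qquad T=\Big\lceil\frac2\eta\log\frac{4n}\kappa\Big\rceil,\qquad N=nT.$$
Let $k\ge4$ be the least integer with $2^k\ge2^{r+1}L/\kappa$, where $L=2^{16+6r}k$. Then $k=O(r+\log(1/\varepsilon))$. The errors in Lemma 12 and Proposition 14 are each at most $\kappa\sqrt n$.

Construct $\nu$ by Lemma 15, and define procedures $\hat F_0,\dots,\hat F_r$ recursively.

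> **$\hat F_0(h)$.** Return $s\tanh(h)$ to within $\kappa$.
>
> **$\hat F_{j+1}(h)$.** Let $\Delta=K_{j+1}-K_j$. For each $L$-tuple $(Y_1,\dots,Y_L)$ of atoms of $\nu$, let $\xi=L^{-1/2}\sum_iY_i$. For $t=0,\dots,T$:
>
> 1. Compute a rational vector $\hat y_t$ within $\kappa/(4n)$ of $y_t=h+B_t\xi+\sum_{i<t}\omega_{ti}\Delta v_i$.
> 2. Set $v_t=\hat F_j(\hat y_t)$.
>
> Return the $\nu^{\otimes L}$-weighted average of $v_T$, rounded to within $\kappa$.

*Accuracy.* Let $\varepsilon_j=\sup_h|\hat F_j(h)-F_j(h)|/\sqrt n$, so $\varepsilon_0\le\kappa$. Since $C_j\le2n$,
$$|v_t-F_j(y_t)|\le\varepsilon_j\sqrt n+\kappa/2 .$$
Lemma 10 gives $|v_T-\mathcal N(h+B\xi)|\le2\varepsilon_j\sqrt n+\kappa$. Adding the errors from Proposition 14, Lemma 12 and the final rounding, we obtain $\varepsilon_{j+1}\le2\varepsilon_j+4\kappa$. Hence $\varepsilon_r\le5\cdot2^r\kappa\le\varepsilon$.

*Running time.* One call to $\hat F_{j+1}$ makes at most $(T+1)(N+1)^{4kL}$ calls to $\hat F_j$. The remaining arithmetic, including the approximation of square roots, is polynomial in this number and the input length. The total time is $N^{O(rkL)}$. Since
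$$\log N=O(r+\log(n/\varepsilon)),\qquad rkL\le2^{O(r)}\log^2(1/\varepsilon),$$
this is the claimed bound.

### 5.3 Computing $\Psi_K(h)$

We integrate $F_K$ from $h$ to a strong field, where $\Psi_K$ is nearly explicit. Choose $\sigma\in\{\pm1\}^n$ with $\sigma_ih_i=|h_i|$. Put
$$H=r+\lceil\log(1/\varepsilon)\rceil,\qquad h'=h+H\sigma-sK\sigma .$$
Use $\cosh x=\frac12e^{\sigma_ix}(1+e^{-2\sigma_ix})$, and absorb the linear exponential by shifting the Gaussian. This gives
$$\Psi_K(h')=-sn\log2+s\langle\sigma,h'\rangle+\tfrac12\sigma^\top K\sigma+\log\mathbb E\,V^s,$$
where
$$V=\prod_i\big(1+e^{-2(|h_i|+H+\sigma_i\zeta_i)}\big)\ge1 .$$

For $S\subseteq\{1,\dots,n\}$, we have $\mathbb E\exp(-2\sum_{i\in S}\sigma_i\zeta_i)\le e^{2\|K\||S|}$. Also $\|K\|\le r/4$. Expanding the product therefore gives
$$\mathbb EV\le(1+e^{-2H+2\|K\|})^n\le e^{\varepsilon n/2}.$$
By Jensen's inequality, $1/\mathbb EV\le\mathbb EV^{-1}\le1$. So $|\log\mathbb EV^s|\le\varepsilon n/2$ for both signs, and we know $\Psi_K(h')$ within $\varepsilon n/2$.

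It remains to evaluate
$$\Psi_K(h')-\Psi_K(h)=\int_0^1\big\langle F_K(h+t(h'-h)),\,h'-h\big\rangle\,dt .$$
Here $|h'-h|\le2H\sqrt n$, so the integrand is $8H^2n^2$-Lipschitz in $t$. Take a Riemann sum with $\lceil64H^2n/\varepsilon\rceil$ nodes. Evaluate $F_K$ at each node by Section 5.2, with accuracy parameter $\varepsilon/(16H)$. Each of these two steps contributes an error of at most $\varepsilon n/8$. The running time keeps the stated form. ∎

## 6. Proofs of the main results

Take $s=1$ except in the last proof. Adding $cI$ to $J$ leaves the Gibbs measure unchanged and adds $cn/2$ to $\log Z$.

**Proof of Theorem 1.** Let $\Lambda=1-\delta/2$. By approximating $\lambda_{\min}(J)$, find a rational $c$ such that $K=J+cI$ satisfies $0\preceq K\preceq\Lambda I$. Put
$$t_j=\min\{1-(3/4)^j,\Lambda\},\qquad K_j=(t_j/\Lambda)K,\qquad C_j=(4/3)^j .$$
Lemma 6, applied to the increment from $0$ to $K_j$, gives $\chi(K_j)\le1/(1-t_j)\le C_j$. Also $\|K_{j+1}-K_j\|\le t_{j+1}-t_j\le1/(4C_j)$.

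The sequence reaches $K$ after $r=O(\log(1/\delta))$ steps. Theorem 7 applies, with $2^{O(r)}=\delta^{-O(1)}$. ∎

**Proof of Corollary 2.** Let $\alpha\le1$. Shift $J$ to have trace zero, so that $\|J\|\le1$. Replacing $J$ by $(1-\varepsilon)J$ changes $\log Z$ by at most $\varepsilon n/2$. Apply Theorem 1 with $\delta=\varepsilon$ and accuracy $\varepsilon/2$. The statement for $\alpha>1$ is the theorem of [GKK] quoted in Section 1.1. ∎

**Proof of Theorem 3.** Take $K=J+\Lambda I$, $r=\lceil8C\Lambda\rceil$, $K_j=(j/r)K$ and $C_j=C$. This is a ladder, so Theorem 7 applies. ∎

**Proof of Corollary 4.** Write $J=\beta G$, where $G$ is symmetric with independent $N(0,1/n)$ entries above the diagonal. With high probability, $\|G\|\le3$.

Wang [Wa, Theorem 3.1] proves that, for each fixed $\beta'<1/2$, with probability $1-o(1)$, Glauber dynamics for $\mu_{\beta'G,h}$ has spectral gap $\Omega_{\beta'}(1/n)$ simultaneously for all $h$. Testing this Poincaré inequality on linear functions gives $\sup_h\|\operatorname{Cov}(\mu_{\beta'G,h})\|\le C(\beta')$.

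By Lemma 6 and invariance under diagonal shifts, the bound $2C(\beta')$ survives any perturbation of width at most $1/(2C(\beta'))$. It therefore holds on a fixed open interval of inverse temperatures around $\beta'$. It also survives rounding $G$ to $O(\log(n/\varepsilon))$ bits, which changes $\log Z$ and the mean negligibly. Finitely many such intervals cover $[0,\beta]$, so Theorem 3 applies. ∎

**Proof of Theorem 5.** Take $s=-1$. For every $K\succeq0$, identity (1) gives $\nabla^2\Psi_K\succeq-I$. Since $1/\cosh$ is log-concave, Prékopa's theorem gives $\nabla^2\Psi_K\preceq0$. Thus $\chi(K)\le1$, and equal steps form a ladder of length $O(1+\|K\|)$.

*Reduction to Gaussian measure.* Let $A$ have rows $a_i$. Since $P$ is bounded, $A$ has rank $d\le m$. The projection $R=A(A^\top A)^{-1}A^\top$ is rational. A linear change of variables with known determinant makes $A^\top A=I$ and leaves $R$ unchanged. After this change, $|a_i|\le1$, and $|x|^2=|Ax|^2\le m$ on $P$. With $\Gamma=N(0,\varepsilon^{-1}I_d)$, we get
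$$\log\operatorname{vol}(P)=\tfrac d2\log(2\pi/\varepsilon)+\log\Gamma(P)+O(\varepsilon m).\tag{7}$$

*Smoothing the constraints.* Choose an integer $\lambda=\lambda(\varepsilon)$ with $\theta:=e^{-2\lambda\varepsilon}\le\varepsilon^2$. Define
$$f(u)=\frac1{(1+e^{-2\lambda(1+u)})(1+e^{-2\lambda(1-u)})}=\frac{e^{2\lambda}}{4\cosh(\lambda+\lambda u)\cosh(\lambda-\lambda u)} .$$
Then
$$(1+\theta)^{-2}\,\mathbf 1_{|u|\le1-\varepsilon}\le f(u)\le\mathbf 1_{|u|\le1+\varepsilon}+\theta.\tag{8}$$
Let $M=\int\prod_if(\langle a_i,x\rangle)\,d\Gamma(x)$. The lower bound in (8) gives
$$M\ge(1+\theta)^{-2m}\,\Gamma((1-\varepsilon)P)\ge(1+\theta)^{-2m}(1-\varepsilon)^d\,\Gamma(P).$$

For an upper bound, we use the Khatri–Šidák inequality: $\Gamma(E\cap S)\ge\Gamma(E)\Gamma(S)$ whenever $E$ is symmetric and convex and $S$ is a symmetric slab. Each slab $S_i=\{|\langle a_i,x\rangle|\le1+\varepsilon\}$ has measure at least $\varepsilon/3$. Expanding the upper bound in (8),
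$$M\le\sum_{I\subseteq\{1,\dots,m\}}\theta^{|I|}\,\Gamma\Big(\bigcap_{i\notin I}S_i\Big)\le\Big(1+\frac{3\theta}\varepsilon\Big)^m\Gamma((1+\varepsilon)P)\le(1+3\varepsilon)^m(1+\varepsilon)^d\,\Gamma(P).$$
Hence $\log M=\log\Gamma(P)+O(\varepsilon m)$.

*Computing $M$.* In dimension $n=2m$,
$$\log M=m(2\lambda-\log4)+\Psi_K(\lambda\mathbf 1),\qquad K=\frac{\lambda^2}\varepsilon\begin{pmatrix}R&-R\\-R&R\end{pmatrix}.$$
The bound $\|K\|\le2\lambda^2/\varepsilon$ depends only on $\varepsilon$. So Theorem 7 computes $\log M$ within $O(\varepsilon m)$ in polynomial time. Combine this with (7) and rescale $\varepsilon$. ∎

## References

* [AJKPV] N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong. Entropic independence: optimal mixing of down-up random walks. STOC 2022.
* [BaBa] A. Barvinok, N. Barvinok. More on zeros and approximation of the Ising partition function. *Forum Math. Sigma* 9 (2021), e46.
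* [BB] R. Bauerschmidt, T. Bodineau. A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* 276 (2019), 2582–2588.
* [BHLLR] F. Bencs, B. Huang, D. Z. Lee, K. Liu, G. Regts. On zeros and algorithms for disordered systems: mean-field spin glasses. arXiv:2507.15616.
* [BR] A. Barvinok, M. Rudelson. A quick estimate for the volume of a polyhedron. arXiv:2112.06322.
* [BS] S. Bhattacharya, S. Sen. Causal effect estimation under network interference with mean-field methods. arXiv preprint, July 2024.
* [CE] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
* [Da] D. Dadush. A deterministic polynomial space construction for ε-nets under any norm. arXiv:1311.6671.
* [EKZ] R. Eldan, F. Koehler, O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probab. Theory Related Fields* 182 (2022), 1035–1051.
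* [GKK] A. Galanis, A. Kalavasis, A. V. Kandiros. On sampling from Ising models with spectral constraints. RANDOM 2024; arXiv:2407.07645.
* [JKR] V. Jain, F. Koehler, A. Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective. STOC 2019.
* [Ka] D. M. Kane. A small PRG for polynomial threshold functions of Gaussians. FOCS 2011.
* [MR] A. Montanari, M. Ren. Free energy of Ising models under a spectral condition. arXiv:2608.06500.
* [Wa] S. Wang. Optimal mixing of Glauber dynamics for the Sherrington–Kirkpatrick model at β < 1/2. arXiv:2608.22159.
* [Wu] Q. Wu. Approximate counting for mixed p-spin glasses in weak external fields via cluster expansion. arXiv:2610.37630.
* [Yi] Z. Yi. Diffuse Gaussian truncation for deterministic approximate counting. arXiv:2609.04079.
* [YZ] Y. Yin, X. Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741.
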